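\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\mb}{\mathbb}
\newcommand{\mc}{\mathcal}\newcommand{\eps}{\varepsilon}
\newcommand{\A}{\mathsf{A}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\one}{\mathbf{1}}

\title{Perfect Matchings in Sparse Quasirandom Hypergraphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a deterministic sufficient condition for a sparse $k$-uniform hypergraph to have a perfect matching: nearly equal degrees, small discrepancy, and rapid mixing of the random walk on its vertices. The condition applies to hypergraphs of degree $n^{o(1)}$, far below the density at which absorbers appear, and it yields an optimally spread measure on perfect matchings.

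We deduce that a hypergraph of density $p$ and positive relative minimum degree has a perfect matching once its normalized second eigenvalue is at most $\exp(-C\sqrt{\log(2/p)})$. Earlier work required $o(p^{k/2})$. We also transfer the vertex-degree Dirac threshold to every host with a polynomial spectral gap, give a short proof and a robust version of Morris's theorem on clique factors, and show that every Latin square of order $N$ and small discrepancy has $(\e^{-1/2}+o(1))N!^2/N^N$ transversals.
\end{abstract}

\maketitle

\section{Introduction}

Most theorems that produce a perfect matching in a $k$-uniform hypergraph (a \emph{$k$-graph}) assume that it is either dense or random. In the dense case one uses absorption. In the random case one uses the theorem of Johansson, Kahn, and Vu \cite{JKV}, or its proof through spread measures \cite{FKNP}. Pham, Sah, Sawhney, and Simkin \cite{PSSS} combined the two settings by constructing spread measures inside dense hosts. They also raised the problem of obtaining resilience results by related methods.

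In a resilience problem the hypergraph is sparse and is chosen by an adversary. This leads to a more basic question: \emph{which deterministic property of a sparse random hypergraph is responsible for its perfect matchings?} For graphs the answer is expansion. For $k\ge3$, regularity and small codegrees give an almost perfect matching \cite{PS}, but the usual way of completing it is unavailable. Indeed, if $p=o(n^{-k/2})$, a first moment calculation shows that with high probability (w.h.p.) no two distinct matchings of bounded size in $\mb G^{(k)}(n,p)$ cover the same vertices. There are then no nontrivial absorbers of bounded size. See \cite{FK,Nen} for discussions of the limits of combinatorial arguments here.

We show that expansion is again an answer, provided that it is strong by a factor $n^{o(1)}$. Our proof estimates the number of perfect matchings directly, and it shows that the natural measure on them is spread.

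\begin{definition}
A random subset $M$ of a finite set $X$ is \emph{$q$-spread} if $\mb P[S\subseteq M]\le q^{|S|}$ for all $S\subseteq X$.
\end{definition}

Write $X(q)$ for the binomial random subset of $X$ of density $\min(q,1)$.

\begin{theorem}[\cite{FKNP}]\label{thm:FKNP}
There is an absolute constant $C$ such that if $\mc F\subseteq 2^X$ supports a $q$-spread distribution, then $X(Cq\log|X|)$ contains a member of $\mc F$ with probability tending to $1$ as $|X|\to\infty$.
\end{theorem}

We use Theorem~\ref{thm:FKNP} only to state consequences for random subgraphs. We first give our general criterion, and then four applications.

\subsection{A criterion for perfect matchings}

Fix $k\ge2$ and a set $V$ of $n=kN$ vertices. Let $\mc K$ be either the complete $k$-graph on $V$ or a complete $k$-partite $k$-graph on $V$ with parts of size $N$. Let $\kappa$ be the reciprocal of its vertex degree. For $f\colon\mc K\to\mb R$ and a matching $M$ put $f^M=\prod_{e\in M}f_e$, and let $\Phi(f)$ be the sum of $f^M$ over all perfect matchings. Let $\A_f$ be the symmetric matrix with zero diagonal and
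\[\A_f(x,y)=\sum_{e\supseteq\{x,y\}}f_e\qquad(x\ne y).\]
For a matrix, $\|\cdot\|_\infty$ denotes the largest absolute row sum.

\begin{definition}
A weighting $w\colon\mc K\to[0,\infty)$ is \emph{$(\gamma,t)$-quasirandom} if $\xi=w-\kappa$ satisfies:
\begin{enumerate}[label=\textbf{Q\arabic*}]
\item\label{Q1} $|\sum_{e\ni x}\xi_e|\le\gamma$ for every $x\in V$;
\item\label{Q2} $|\sum_e\xi_e\prod_{x\in e}z_x|\le\gamma n$ for every $z\in\mb C^V$ with $\|z\|_\infty\le1$;
\item\label{Q3} $\|\A_\xi^t\|_\infty\le\gamma^t$.
\end{enumerate}
\end{definition}

The main example is $w=\one_H/D$, where $H$ has average degree $D$. Then \ref{Q1} says that $H$ is nearly regular. Condition \ref{Q2} is a discrepancy bound: by multilinearity it follows, with a loss depending only on $k$, from the corresponding bound on the number of edges between any $k$ vertex sets. Condition \ref{Q3} says that the random walk on the vertices of $H$ mixes in $t$ steps.

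\begin{theorem}\label{thm:main}
For every $k\ge2$ there are $c,C>0$ such that the following holds. Let $t\ge1$ be an integer, let $1/n\le\gamma\le c^t$, and let $w$ be $(\gamma,t)$-quasirandom. Then
\[\Phi(w)=\Phi(\kappa)\exp(\pm\gamma^cn).\]
In particular, the support of $w$ has a perfect matching. Moreover, a perfect matching $M$ chosen with probability $w^M/\Phi(w)$ satisfies $\mb P[S\subseteq M]\le\prod_{e\in S}Cw_e$ for all $S\subseteq\mc K$.
\end{theorem}

Here is an outline of the proof. Expanding $w=\kappa+\xi$ expresses $\Phi(w)/\Phi(\kappa)$ as an average, over $\theta\approx1$, of
\[Z_\theta=\sum_M\theta^{|M|}\xi^M,\]
where $M$ ranges over \emph{all} matchings. It therefore suffices to bound this signed sum from below. We show, simultaneously for all $R\subseteq V$, that the matchings covering $R$ contribute a fraction of $Z_\theta$ that is exponentially small in $|R|$. For large $R$ this follows from \ref{Q2} and Cauchy's estimate. For small $R$ we expand according to the edge covering one vertex of $R$. The resulting recursion is not a contraction in absolute value. It becomes one if we follow its linear part for $t$ steps, starting at a vertex from which the walk is unlikely to return to $R$.

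The recursion is a case of the Kirkwood--Salsburg equations for polymer systems \cite{GK}. Non-vanishing of multidimensional permanents that are entrywise close to a constant is due to Barvinok (see \cite{Bar}). Integral formulas of our type go back to Godsil \cite{God} and were used by Godsil and McKay \cite{GM}. Closest to our approach is the work of Eberhard, Manners, and Mrazovi\'c \cite{EMM} on Latin squares, which also expands around the uniform weighting and treats small and large sets separately.

\subsection{Perfect matchings in hypergraph expanders}

Let $H$ be a nonempty $k$-graph on $n$ vertices, with density $p=k!\,e(H)/n^k$ and average degree $D=pn^{k-1}/(k-1)!$. For real functions $f_i$ on $V$, let $e_H(f_1,\dots,f_k)$ be the sum of $\prod_if_i(x_i)$ over all ordered edges $(x_1,\dots,x_k)$. We identify sets with their indicator functions.

\begin{definition}\label{def:expander}
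We call $H$ a \emph{$\lambda$-expander} if for all $f_1,\dots,f_k$,
\[\Big|e_H(f_1,\dots,f_k)-p\prod_{i=1}^k\sum_xf_i(x)\Big|\le\lambda D\,\|f_1\|_2\|f_2\|_2\prod_{i=3}^k\|f_i\|_\infty.\]
\end{definition}

For regular graphs the least such $\lambda$ is the normalized second eigenvalue. In general, a $k$-graph with second eigenvalue $\beta$ in the sense of Friedman and Wigderson \cite{FW} is an $O(\beta/(pn^{k/2}))$-expander. Definition~\ref{def:expander} remains meaningful at much lower densities: routine estimates show that a random $k$-graph with $D\ge\log^2n$ satisfies it with $\lambda=D^{-1/2}\log^{O(1)}n$.

\begin{theorem}\label{thm:expander}
For $k\ge2$ and $\alpha>0$ there is $C>0$ such that the following holds for all large $n\in k\mb N$. Let $H$ be an $n$-vertex $k$-uniform $\lambda$-expander with density $p$, average degree $D$, and minimum degree at least $\alpha D$. If
\[\lambda\le\exp\big(-C\sqrt{\log(2/p)}\big),\]
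then $H$ has a perfect matching. In fact, there is an $O_{k,\alpha}(1/D)$-spread distribution on its perfect matchings, so w.h.p.\ $H(O_{k,\alpha}(\log n/D))$ has a perfect matching.
\end{theorem}

For constant $p$, existence is due to Lenz and Mubayi \cite{LM}. The best previous result we know in the sparse case is that of H\`an, Han, and Morris \cite{HHM}. In eigenvalue terms it requires $\beta/(pn^{k/2})=o(p^{k/2})$, which forces $D=\omega(n^{k-2})$. Theorem~\ref{thm:expander} applies already at degree $\exp(O(\sqrt{\log n}))$.

\begin{remark}
Every regular $k$-graph is an $O_k(1)$-expander, so the bound on $\lambda$ is optimal up to a factor $n^{o(1)}$. We do not know whether a small constant $\lambda$ always suffices. Our argument loses a constant factor at each step of the random walk, and it does not reach expanders of bounded or polylogarithmic degree.
\end{remark}

\subsection{Dirac thresholds relative to an expander}

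Let $\delta^+_{1,k}$ be the vertex-degree Dirac threshold. That is, it is the least number such that, for each $\eps>0$ and all large $n\in k\mb N$, every $n$-vertex $k$-graph of minimum degree at least $(\delta^+_{1,k}+\eps)\binom n{k-1}$ has a perfect matching. We will not need its value.

\begin{theorem}\label{thm:dirac}
Fix $k\ge2$ and $\eps\in(0,1)$, and let $n\in k\mb N$ be large. Let $\Gamma$ be an $n$-vertex $k$-uniform $n^{-\eps}$-expander of average degree $D$. Then every spanning subgraph $H\subseteq\Gamma$ of minimum degree at least $(\delta^+_{1,k}+\eps)D$ has an $O_{k,\eps}(1/D)$-spread distribution on its perfect matchings.
\end{theorem}

For complete $\Gamma$ this is the vertex-degree case of the robust Dirac theorem proved in \cite{PSSS} and, independently, by Kang, Kelly, K\"uhn, Osthus, and Pfenninger \cite{KKKOP}. For $\Gamma=\mb G^{(k)}(n,p)$, Ferber and Kwan \cite{FK} proved existence when $p\ge\max(n^{-k/2+\eps},Cn^{2-k})$. Theorem~\ref{thm:dirac} needs no randomness in the host, and allows its degree to be an arbitrarily small power of $n$.

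The proof follows the scheme used for clique factors in \cite{PSSS}. We take a regular partition, cover the exceptional vertices and balance the parts by a random greedy process, and apply Theorem~\ref{thm:main} to what remains.

\subsection{$K_r$-factors in pseudorandom graphs}

\begin{theorem}\label{thm:clique}
For $r\ge3$ there is $c'>0$ such that the following holds for $0<\eps\le c'$. Let $G$ be a $d$-regular graph on $n\in r\mb N$ vertices, with $p=d/n>0$, whose nontrivial eigenvalues are at most $\eps p^{r-2}d$ in absolute value. Then $G$ has
\[\frac{n!}{(n/r)!\,r!^{n/r}}\,p^{(r-1)n/2}\exp(\pm\eps^{c'}n)\]
$K_r$-factors. The uniform distribution on them is $O_r(n^{1-r}p^{-\binom r2})$-spread on the set of $r$-cliques.
\end{theorem}

The existence of a factor is a theorem of Morris \cite{Mor}, whose case $r=3$ settled a conjecture of Krivelevich, Sudakov, and Szab\'o \cite{KSS}. We add the count and the spread, and the deduction from Theorem~\ref{thm:main} takes under a page.

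\subsection{Transversals in Latin squares}

We view a Latin square $L$ of order $N$ as a $3$-partite $3$-graph on its rows, columns, and symbols. Its transversals are then its perfect matchings.

\begin{theorem}\label{thm:latin}
There is an absolute constant $\gamma_0>0$ such that the following holds. Suppose that
\[\big|e_L(X,Y,Z)-|X||Y||Z|/N\big|\le\gamma_0N^2\]
for all sets $X,Y,Z$ of rows, columns, and symbols. Then $L$ has $(\e^{-1/2}+o(1))N!^2/N^N$ transversals.
\end{theorem}

Kwan \cite{Kwa} proved that almost all Latin squares have a transversal. The asymptotic formula was obtained in \cite{EMM} under a spectral hypothesis on an operator acting on row--column pairs. Theorem~\ref{thm:latin} shows that control of edge counts between linear-sized sets is enough.

\subsection{Organization}
Section~\ref{sec:prelim} contains some standard tools. We bound the signed sums in Section~\ref{sec:signed} and deduce Theorem~\ref{thm:main} in Section~\ref{sec:spread}. Sections~\ref{sec:expander}--\ref{sec:latin} contain the four applications and are independent of one another.

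\subsection{Notation}
Norms and inner products of vectors use counting measure. For matrices, $\|\cdot\|_2$ is the operator norm, while absolute values and inequalities are entrywise. The $n\times n$ matrix with all entries $1/n$ is $J$. We write $a\ll b$ when $a$ is chosen sufficiently small in terms of $b$.

\section{Preliminaries}\label{sec:prelim}

\begin{lemma}\label{lem:flat}
Let $Q,E$ be symmetric $n\times n$ matrices with $\|Q\|_\infty,\|E\|_\infty\le L$ and $|Q-E|\le LJ$. Then $|Q^i-E^i|\le iL^iJ$ for all $i\ge1$.
\end{lemma}
\begin{proof}
Write $Q^i-E^i=\sum_{a=0}^{i-1}Q^a(Q-E)E^{i-1-a}$ and bound each term.
\end{proof}

\begin{lemma}\label{lem:basic}
Let $H$ be a $\lambda$-expander and let $P=\A_{\one_H}/D$.
\begin{enumerate}[(a)]
\item $\|P-(k-1)J\|_2\le\lambda$. In particular, all codegrees are at most $(k/n+\lambda)D$, and $\langle\one_S,P\one_S\rangle\le(k|S|/n+\lambda)|S|$ for all $S\subseteq V$.
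\item For all sets $X_2,\dots,X_k$ we have $\sum_x\big(e_H(\{x\},X_2,\dots,X_k)-p\prod_i|X_i|\big)^2\le\lambda^2D^2n$.
\item Every $B\subseteq V$ can be ordered so that each $x\in B$ lies in at most $(k|B|/n+\lambda)D$ edges containing an earlier vertex of $B$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (a), take $f_3=\dots=f_k=1$ in Definition~\ref{def:expander}. For (b), take $f_i=\one_{X_i}$ for $i\ge2$ and optimize over $f_1$. For (c), part (a) shows that every nonempty $S\subseteq B$ has a vertex $x$ with $(P\one_S)(x)\le k|B|/n+\lambda$. Put it last and recurse.
\end{proof}

\begin{lemma}\label{lem:chernoff}
Let $X_1,\dots,X_s\in[0,b]$ be an adapted sequence whose conditional expectations always sum to at most $\mu$. Then $\mb P[\sum X_i\ge2\mu]\le\exp(-\mu/(4b))$.
\end{lemma}
\begin{proof}
Since $\e^u\le1+(\e-1)u$ on $[0,1]$, we have $\mb E\exp(\sum X_i/b)\le\exp((\e-1)\mu/b)$. Apply Markov's inequality.
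\end{proof}

For disjoint sets put $d(X_1,\dots,X_k)=e_H(X_1,\dots,X_k)/\prod|X_i|$. A tuple $(V_1,\dots,V_k)$ is \emph{$(\eta,p)$-regular} if $|d(X_1,\dots,X_k)-d(V_1,\dots,V_k)|\le\eta p$ whenever $X_i\subseteq V_i$ and $|X_i|\ge\eta|V_i|$ for all $i$. The following sparse regularity lemma of Kohayakawa and R\"odl is used only for Theorem~\ref{thm:dirac}; see \cite[Section~4]{FK} for the hypergraph form.

\begin{lemma}\label{lem:regularity}
For all $k$ and $\eta>0$ there are $m_1$ and $\eta'>0$ with the following property. Let $n$ be large, and let $H$ be an $n$-vertex $k$-graph with $d(X_1,\dots,X_k)\le2p$ for all disjoint sets of size at least $\eta'n$. Then $V$ has an equipartition into $m\in[1/\eta,m_1]$ parts such that all but $\eta\binom mk$ of the $k$-sets of parts are $(\eta,p)$-regular.
\end{lemma}

\section{Signed sums over matchings}\label{sec:signed}

In this section and the next, $w$ satisfies the hypotheses of Theorem~\ref{thm:main}, and implicit constants depend only on $k$. Put
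\[\eta=\gamma^{1/(4k+2)},\qquad\delta=\eta^{1/(k+1)}.\]
By taking $c$ small we may assume that $\delta\le L^{-t}$ for any prescribed constant $L=L(k)$. We may also assume that $\eta n$ is large, since $n\ge1/\gamma$.

Let $K=\A_\xi$ and $Q=\A_w+\A_\kappa$. By \ref{Q1},
\begin{equation}\label{eq:abs}
\sum_{e\ni x}|\xi_e|\le3\quad(x\in V),\qquad|K|\le\A_{|\xi|}\le Q,\qquad\|Q\|_\infty\le3k.
\end{equation}
For $S,R\subseteq V$ define
\[a(S)=\sum_{M:\,V(M)=S}\xi^M,\qquad Z_\theta(R)=\sum_{M:\,V(M)\supseteq R}\theta^{|M|}\xi^M,\qquad Z_\theta=Z_\theta(\emptyset),\]
where $M$ ranges over matchings of $\mc K$, including the empty one.

The first lemma handles large sets. It is the only place where \ref{Q2} is used.

\begin{lemma}\label{lem:large}
For every $j$ we have $\sum_{|S|=kj}|a(S)|\le(3N)^j/j!$. If $kj\ge\eta n$, then also $\sum_{|S|=kj}|a(S)|\le\eta^{3kj}$.
\end{lemma}
\begin{proof}
The first bound holds because $\sum_e|\xi_e|\le3N$. For the second, $a(S)$ is the coefficient of $\prod_{x\in S}z_x$ in $(\sum_e\xi_e\prod_{x\in e}z_x)^j/j!$. Cauchy's estimate on the unit polydisc and \ref{Q2} give $|a(S)|\le(\gamma n)^j/j!$. Hence the sum is at most
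\[\binom n{kj}\frac{(\gamma n)^j}{j!}\le\Big(\frac\e\eta\Big)^{kj}\Big(\frac{\e k\gamma}\eta\Big)^j=\big(k\e^{k+1}\eta^{3k+1}\big)^j\le\eta^{3kj}.\qedhere\]
\end{proof}

The next lemma selects the vertex at which we expand a small set.

\begin{lemma}\label{lem:escape}
Every nonempty $R\subseteq V$ contains a vertex $x_0$ with
\[\sum_{i=1}^t(Q^i\one_R)(x_0)\le(12k)^t\big(\gamma+|R|/n\big).\]
\end{lemma}
\begin{proof}
As $K$ is symmetric, \ref{Q3} gives $\|K\|_2\le\gamma$. Also $0\le Q-K=2\A_\kappa\le2kJ$. By Lemma~\ref{lem:flat},
\[\langle\one_R,Q^i\one_R\rangle\le\gamma|R|+i(3k)^i|R|^2/n.\]
Sum over $1\le i\le t$ and average over $R$.
\end{proof}

We can now prove the main estimate.

\begin{lemma}\label{lem:signed}
For all $\theta\in[0,2]$ we have $\e^{-\eta n}\le Z_\theta\le\e^{\eta n}$ and
\begin{equation}\label{eq:claim}
|Z_\theta(R)|\le\eta\delta^{|R|}Z_\theta\qquad\text{for all }R\ne\emptyset.
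\end{equation}
\end{lemma}
\begin{proof}
Removing an edge $e$ from a matching leaves a matching that avoids $e$. Inclusion--exclusion over the vertices of $e$ therefore gives
\begin{align}
Z_\theta(R)&=\theta\sum_{e\ni x}\xi_e\sum_{T\subseteq e}(-1)^{|T|}Z_\theta\big((R\setminus e)\cup T\big)\qquad(x\in R),\label{eq:KS}\\
\frac{d}{d\theta}Z_\theta&=\sum_e\xi_e\sum_{T\subseteq e}(-1)^{|T|}Z_\theta(T).\label{eq:derivative}
\end{align}

\textit{Step 1: Reduction to a self-improving bound.}
We have $Z_0=1$ and $Z_0(R)=0$ for $R\ne\emptyset$. Let $\theta^*$ be the supremum of those $\theta\le2$ for which positivity of $Z_\theta$ and \eqref{eq:claim} hold throughout $[0,\theta]$. On $[0,\theta^*)$, equations \eqref{eq:derivative} and \eqref{eq:abs} together with \ref{Q1} give
\[\Big|\frac{d}{d\theta}\log Z_\theta\Big|\le\gamma n+3N2^k\eta\delta\le\eta n/2.\]
By continuity, all conclusions of the lemma hold on $[0,\theta^*]$. We will show that at $\theta=\theta^*$ the bound \eqref{eq:claim} holds with an extra factor $1/2$. This forces $\theta^*=2$. From now on $\theta=\theta^*$, and we omit the subscript.

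\textit{Step 2: Large sets.}
Suppose that $|R|>\eta n$. Lemma~\ref{lem:large} gives
\[|Z(R)|\le\sum_{j\ge|R|/k}2^j\eta^{3kj}\le2(2\eta^3)^{|R|}.\]
Since $Z\ge\e^{-\eta n}\ge\e^{-|R|}$, we obtain $|Z(R)|/Z\le2(2\e\eta^3)^{|R|}\le\eta\delta^{|R|}/2$.

\textit{Step 3: A linear equation for small sets.}
Suppose that $1\le|R|\le\eta n$. Choose $x_0\in R$ by Lemma~\ref{lem:escape} and let $R_0=R\setminus\{x_0\}$. Define
\[f(x)=\frac{Z(R_0\cup\{x\})}{\eta\delta^{|R|}Z}\quad(x\notin R_0),\qquad f(x)=0\quad(x\in R_0).\]
Then $\|f\|_\infty\le1$, and we must prove that $|f(x_0)|\le1/2$.

The empty set is not covered by \eqref{eq:claim}. To allow for it, put $\omega=1/\eta$ if $|R|\le k$ and $\omega=1$ otherwise. In both cases
\begin{equation}\label{eq:omega}
\omega\big(\gamma+|R|/n\big)\le2\eta,
\end{equation}
and every set $R'$ with $|R'|\ge|R|-k$ satisfies $|Z(R')|\le\omega\delta^{-k}\cdot\eta\delta^{|R|}Z$.

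Fix $x\notin R_0$ and let $h=Q\one_R$. Apply \eqref{eq:KS} to $R_0\cup\{x\}$ at the vertex $x$, and divide by $\eta\delta^{|R|}Z$. The edges $e\ni x$ that meet $R_0$ have $\sum|\xi_e|\le h(x)$, so they contribute $O(\omega\delta^{-k}h(x))$. For the other edges the argument of $Z$ is $R_0\cup T$, and there are three kinds of term.
\begin{itemize}
\item If $T\subseteq\{x\}$, then $Z(R_0\cup T)$ does not depend on $e$. By \ref{Q1}, the weights of the edges in question sum to at most $\gamma+h(x)$ in absolute value. These terms contribute $O(\omega\delta^{-k}(\gamma+h(x)))$.
\item The terms $T=\{y\}$ with $y\ne x$ contribute $-\theta(Kf)(x)+O(h(x))$. The error comes from restoring the edges that meet $R_0$.
\item If $|T|\ge2$, then $|R_0\cup T|>|R|$. By \eqref{eq:claim} and \eqref{eq:abs}, these terms contribute $O(\delta)$.
\end{itemize}
By \eqref{eq:omega} we have $\omega\delta^{-k}\gamma\le2\delta$. Also $|f+\theta Kf|\le6k$ on $R_0$. Therefore $g=f+\theta Kf$ satisfies the pointwise bound
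\begin{equation}\label{eq:g}
|g|\le O(1)\big(\delta+\one_{R_0}+\omega\delta^{-k}Q\one_R\big).
\end{equation}

\textit{Step 4: Following the walk.}
Iterating $f=g-\theta Kf$ gives
\[f=(-\theta K)^tf+\sum_{i=0}^{t-1}(-\theta K)^ig.\]
We evaluate this at $x_0$. The first term is at most $(2\gamma)^t\le\delta$ by \ref{Q3}. For the others we use $|K|\le Q$, the bound \eqref{eq:g}, and $\one_{R_0}(x_0)=0$. This gives
\[|f(x_0)|\le O(1)^t\Big(\delta+\omega\delta^{-k}\sum_{i=1}^t(Q^i\one_R)(x_0)\Big)\le O(1)^t\big(\delta+\eta\delta^{-k}\big)=O(1)^t\delta,\]
by the choice of $x_0$ and \eqref{eq:omega}. The right side is at most $1/2$ when $c$ is small.
\end{proof}

\section{A spread distribution on perfect matchings}\label{sec:spread}

Let $\phi(m)$ be $\kappa^m$ times the number of perfect matchings of the hypergraph obtained from $\mc K$ by deleting the vertices of $N-m$ disjoint edges. Thus $\phi(N)=\Phi(\kappa)$.

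\begin{lemma}\label{lem:gamma}
There are constants $L\ge1$ and $c_1>0$, depending only on $k$, and a positive random variable $\Theta$, such that for large $N$ and all $0\le j\le N$,
\[\mb E\,\Theta^j=\frac{\phi(N-j)}{\phi(N)},\qquad\mb E\big[\Theta^j\one_{\Theta>2}\big]\le L^j\e^{-c_1N}.\]
Moreover, $\Theta\to1$ in probability as $N\to\infty$.
\end{lemma}
\begin{proof}
We have $\phi(m)=\kappa^m(km)!/(m!\,k!^m)$ in the complete case and $\phi(m)=\kappa^mm!^{k-1}$ in the partite case. Both have the form
\[\phi(m)=b^m\prod_{i=1}^{k-1}a_i(a_i+1)\cdots(a_i+m-1),\]
with $(b,a_i)=(\kappa k^k/k!,\,i/k)$ and $(b,a_i)=(\kappa,1)$ respectively. In each case $1\le bN^{k-1}\le1+O(1/N)$.

Let $G_1,\dots,G_{k-1}$ be independent Gamma variables, with $G_i$ of shape $N+a_i$, and put $\Theta=1/(b\prod_iG_i)$. The moment formula and the convergence in probability are immediate. Since $m+a_i\ge(m+1)/k$ and $N!/(N-j)!\ge(N/\e)^j$, we have $\mb E\,\Theta^j\le(\e k)^{kj}$.

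Under the law tilted by $\Theta^j$, the $G_i$ are Gamma variables of shape $N-j+a_i$. The event $\Theta>2$ requires $G_i\le(1-1/(5k))N$ for some $i$. If $j\le N/(10k)$, its tilted probability is therefore $\e^{-\Omega(N)}$. Otherwise we bound that probability by $1\le\e^{j-N/(10k)}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $S\subseteq\mc K$ be a matching with $s\ge0$ edges, and let $\Phi_S$ be the total $w$-weight of the perfect matchings of $V\setminus V(S)$. Put
\[Z^S_\theta=\sum_{M:\,V(M)\cap V(S)=\emptyset}\theta^{|M|}\xi^M=\sum_{T\subseteq V(S)}(-1)^{|T|}Z_\theta(T).\]
Expanding each $w_e$ as $\kappa+\xi_e$ and applying Lemma~\ref{lem:gamma} gives
\[\Phi_S=\sum_{M:\,V(M)\cap V(S)=\emptyset}\xi^M\phi(N-s-|M|)=\Phi(\kappa)\,\mb E\big[\Theta^sZ^S_\Theta\big].\]

We first discard the event $\Theta>2$. Splitting at $j=\eta N$ and using Lemma~\ref{lem:large},
\[\sum_jL^j\sum_{|U|=kj}|a(U)|\le\eta^{-\eta N}\e^{3L\eta N}+1\le\e^{c_1N/2}.\]
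Consequently
\begin{equation}\label{eq:transfer}
\frac{\Phi_S}{\Phi(\kappa)}=\mb E\big[\Theta^sZ^S_\Theta\one_{\Theta\le2}\big]\pm L^s\e^{-c_1N/2}.
\end{equation}

Let $I=\mb E[Z_\Theta\one_{\Theta\le2}]$. Lemma~\ref{lem:signed} gives $\e^{-\eta n}/2\le I\le\e^{\eta n}$, and so $\e^{-c_1N/2}\le I/2$. Taking $S=\emptyset$ shows that $\Phi(w)=(1\pm1/2)I\Phi(\kappa)$, which proves the counting statement.

For general $S$, the bound \eqref{eq:claim} gives $|Z^S_\theta|\le2^{ks}Z_\theta$ on $[0,2]$. Hence $\Phi_S/\Phi(w)\le2(2^{(k+1)s}+L^s)$, which is at most $C^s$ for $s\ge1$. Since $\mb P[S\subseteq M]=w^S\Phi_S/\Phi(w)$, the proof is complete.
\end{proof}

\section{Perfect matchings in expanders via reweighting}\label{sec:expander}

The vertices of atypical degree in an expander may include entire neighborhoods. We correct their degrees in the order supplied by Lemma~\ref{lem:basic}(c).

\begin{proof}[Proof of Theorem~\ref{thm:expander}]
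Implicit constants depend on $k$ and $\alpha$. Put $u=\sqrt{\log(2/p)}$. We may increase $\lambda$ so that $\lambda=\e^{-Cu}$. Then $\lambda$ is small, and $\lambda\ge1/n$ because $p\ge n^{-k}$. Let $\sigma=\sqrt\lambda$, let $P$ be as in Lemma~\ref{lem:basic}, and let $\mc K$ be complete.

\textit{Step 1: The exceptional set.}
Let $B_0$ be the set of vertices whose degree is not $(1\pm\sigma)D$. Applying Lemma~\ref{lem:basic}(a) to the constant vector gives $|B_0|\le\lambda n$. Starting from $B_0$, repeatedly add a vertex that lies in more than $\sigma D$ edges meeting the current set.

If this produced a set $S$ of size $2|B_0|>0$, we would have $\langle\one_S,P\one_S\rangle>\sigma|S|/2$, contrary to Lemma~\ref{lem:basic}(a). So the process stops at a set $B$ with $|B|\le2\lambda n$. Order $B$ by Lemma~\ref{lem:basic}(c) and place $V\setminus B$ after it. Then every vertex lies in at most $\sigma D$ edges containing an earlier vertex of $B$.

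\textit{Step 2: The weights.}
Give weight $1/D$ to each edge of $H$ that avoids $B$, and weight $0$ to non-edges. Next consider the vertices $x\in B$ in order. At least $\alpha D/2$ edges have $x$ as their first vertex. Give these edges equal weights, chosen so that the weighted degree of $x$ is $1$.

By induction all weights lie in $[0,O(1/D)]$: the weights assigned at earlier vertices of $B$ are at most $2/(\alpha D)$ each, so they contribute at most $2\sigma/\alpha<1$ to the degree of $x$. The resulting weighting $w$ has all degrees $1+O(\sigma)$. This verifies \ref{Q1} with parameter $O(\sigma)$.

\textit{Step 3: Discrepancy and mixing.}
Let $w_0=\one_H/D$. The complete $k$-graph is an $O(1/n)$-expander. Hence $w_0-\kappa$ satisfies \ref{Q2} with parameter $O(\lambda)$, and $\|\A_{w_0-\kappa}\|_2=O(\lambda)$.

The difference $w-w_0$ is $O(1/D)$ on edges meeting $B$ and is zero elsewhere. For nonnegative unit vectors $f,g$, it follows that
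\[\langle f,\A_{|w-w_0|}g\rangle\le\frac{O(1)}D\big(e_H(f\one_B,g,1,\dots)+e_H(f,g\one_B,1,\dots)+e_H(f,g,\one_B,1,\dots)\big),\]
where the last term is absent if $k=2$. By expansion this is $O(\sqrt{|B|/n}+\lambda)=O(\sigma)$. Taking $f,g$ constant gives $\sum_e|w_e-(w_0)_e|=O(\sigma n)$. Thus $w$ satisfies \ref{Q2} with parameter $O(\sigma)$, and $K=\A_{w-\kappa}$ has $\|K\|_2=O(\sigma)\le\lambda^{1/3}$.

The entries of $K$ are $O(1/(pn))$ and $\|K\|_\infty=O(1)$, so each row has Euclidean norm $O((pn)^{-1/2})$. Set $t=\lceil u\rceil+1$ and $\gamma=\lambda^{1/8}$. Cauchy--Schwarz gives
\[\|K^t\|_\infty\le O(p^{-1/2})\lambda^{(t-1)/3}\le O(p^{-1/2})\lambda^{t/24}\gamma^t\le O(p^{-1/2})(p/2)^{C/24}\gamma^t\le\gamma^t.\]
Finally $t\le4u$, so $\gamma\le c^t$ for large $C$. Theorems~\ref{thm:main} and~\ref{thm:FKNP} complete the proof.
\end{proof}

\section{A robust Dirac theorem in sparse hosts}\label{sec:dirac}

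\begin{proof}[Proof of Theorem~\ref{thm:dirac}]
Put $s=\lceil2/\eps\rceil$, $t=2s+1$, and $\gamma=c^t$, with $c$ from Theorem~\ref{thm:main}. Choose
\[1/n\ll\eta\ll\sigma\ll\gamma.\]
Implicit constants depend only on $k$ and $\eps$ unless a subscript indicates otherwise. Let $p$ be the density of $\Gamma$. By expansion, any $k$ disjoint sets of linear size have density $(1+o(1))p$ in $\Gamma$.

\textit{Step 1: The reduced hypergraph.}
Apply Lemma~\ref{lem:regularity} to $H$ to obtain parts $V_1,\dots,V_m$, and put $D_0=p(n/m)^{k-1}$. An edge \emph{crosses} $\tau\in\binom{[m]}k$ if it has one vertex in each $V_i$ with $i\in\tau$. Form the $k$-graph on $[m]$ whose edges are the regular tuples $\tau$ of $H$-density $d_\tau\ge\eps p/4$.

All but $\sqrt\eta m$ indices $i$ lie in at most $\sqrt\eta m^{k-1}$ irregular tuples. For such an $i$, consider the sum of the $H$-degrees in $V_i$. By expansion, edges with two vertices in one part contribute $O(Dn/m^2)$ to it, and each tuple contributes at most $(1+o(1))D_0n/m$. It follows that $i$ has reduced degree at least $(\delta^+_{1,k}+\eps/2)\binom m{k-1}$.

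Delete the other indices, and at most $k-1$ more, so that the number $m'$ of remaining indices is divisible by $k$. The resulting $k$-graph $\mc R$ has minimum degree at least $(\delta^+_{1,k}+\eps/3)\binom{m'}{k-1}$. Fix a perfect matching $\mc M$ of $\mc R$.

\textit{Step 2: The exceptional set.}
Let $B_0$ consist of the following vertices:
\begin{itemize}
\item those in deleted parts;
\item those that, for some tuple, lie in more than $2D_0$ edges of $\Gamma$ crossing it;
\item those in a part of some $\tau\in\mc M$ whose number of $H$-edges crossing $\tau$ is not $(d_\tau/p\pm2\eta)D_0$.
\end{itemize}
By Lemma~\ref{lem:basic}(b) and regularity, $B_0$ has density $O(\sqrt\eta)$ in $V$ and in each part of $\mc R$.

Say that $x$ is \emph{attached} to a set $Y$ if more than $\sigma D$ edges of $\Gamma$ at $x$ meet $Y\setminus\{x\}$, or if more than $\sigma D_0$ such edges cross a tuple of $\mc M$. Suppose that $Y$ has density $O(\sqrt\eta)$ in $V$ and in each part of $\mc R$. Then Lemma~\ref{lem:basic}(b) shows that only $o(n)$ vertices are attached to $Y$.

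Starting from $B_0$, add attached vertices one at a time. Attachment is monotone in $Y$, so the process stops before $\eta n/m$ vertices have been added. Call the result $B$. Order it by Lemma~\ref{lem:basic}(c) and place $V\setminus B$ after it. Every vertex then lies in at most $\sigma D$ edges containing an earlier vertex of $B$.

\textit{Step 3: Covering $B$.}
For each $x\in B$ fix a list $\mc L_x$ of $\lceil\eps D/2\rceil$ edges of $H$ whose first vertex is $x$. Go through $B$ in order. If $x$ is still uncovered, choose a uniformly random edge of $\mc L_x$ disjoint from those already chosen, and call $x$ its \emph{root}. Abort if fewer than half of the edges of $\mc L_x$ are available.

Call a vertex \emph{used} if it is covered but is not a root. For any $y$, the conditional probabilities that $y$ becomes used sum to at most $\sigma D\cdot4/(\eps D)=O(\sigma)$. Let $\nu\colon V\to[0,n^{-\eps/2}]$ have total weight at most $k$. By Lemma~\ref{lem:chernoff},
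\begin{equation}\label{eq:used}
\text{the used vertices have total $\nu$-weight }O(\sigma)
\end{equation}
with probability $1-\exp(-n^{\Omega(1)})$.

We apply this to the uniform distribution on each part. We also apply it to
\[\nu(y)=|\{e\in\mc L:y\in e\setminus\{x\}\}|/|\mc L|,\]
where $\mc L=\mc L_x$ if $x\in B$, and $\mc L$ is the set of $H$-edges at $x$ crossing its tuple of $\mc M$ if $x\notin B$. These functions are small enough by the codegree bound in Lemma~\ref{lem:basic}(a). So w.h.p.\ \eqref{eq:used} holds for all of them. Edges of $\mc L_x$ contain no earlier root, and hence in this event the process does not abort.

\textit{Step 4: Balancing the parts.}
Each part $V_i$ of $\mc R$ now has $n_i=(1-O(\sigma))n/m$ uncovered vertices, and $k$ divides $\sum n_i$. Put $n'=\lfloor(1-\sqrt\sigma)n/m\rfloor$. Blow up each vertex $i$ of $\mc R$ to $n_i-n'$ vertices. These sizes agree up to a factor $1+O(\sqrt\sigma)$, and their sum is divisible by $k$. By the definition of $\delta^+_{1,k}$, the blow-up has a perfect matching. Say it uses $s_\tau$ edges of type $\tau$.

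For each $\tau\in\mc R$, choose $s_\tau$ edges of $H$ in succession, each uniformly among the edges that cross $\tau$ and have all their vertices uncovered. By regularity there are always at least $\eps D_0n/(8m)$ choices. A vertex outside $B$ lies in at most $2D_0$ of them, and $\sum_{\tau\ni i}s_\tau=O(\sqrt\sigma n/m)$. Therefore w.h.p.\ \eqref{eq:used} still holds for the same functions $\nu$, with $O(\sqrt\sigma)$ in place of $O(\sigma)$.

A given edge can be chosen at only one moment of Step 3, with conditional probability $O(1/D)$. It can be chosen at no more than $n$ moments of Step 4, each with conditional probability $O_m(1/(nD))$. Thus the matching built so far is $O_m(1/D)$-spread, also after conditioning on the success of both steps.

\textit{Step 5: Completing the matching.}
Each $\tau\in\mc M$ now has exactly $n'$ uncovered vertices in each of its parts. Let $\mc K$ be the complete $k$-partite $k$-graph on these vertices, and put $w=\one_{H\cap\mc K}/(d_\tau(n')^{k-1})$.

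No remaining vertex is attached to $B$. Together with \eqref{eq:used}, this shows that all $w$-degrees are $1+O(\sqrt\sigma)$, which gives \ref{Q1}. Next, the sum of $w-\kappa$ over the edges between any $k$ subsets of the parts is $O(\eta n')$. This follows from regularity if all the subsets have size at least $2\eta n/m$, and from the expansion of $\Gamma$ otherwise. We obtain \ref{Q2}, and also, for $K=\A_{w-\kappa}$,
\begin{equation}\label{eq:cut}
|\langle f,Kg\rangle|=O(\eta n')\|f\|_\infty\|g\|_\infty.
\end{equation}

For \ref{Q3}, note that $|K|\le Q:=\A_\kappa+\A_{\one_{\Gamma\cap\mc K}}/(d_\tau(n')^{k-1})$. The choice of $B_0$ gives $\|Q\|_\infty=O(1)$. By expansion, $Q$ is the sum of a symmetric matrix with entries $O(1/n')$ and a symmetric matrix $E$ with $\|E\|_2\le n^{-\eps/2}$. In particular $\|E\|_\infty=O(1)$, and the entries of $E^s$ are at most $1/n$ in absolute value.

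By Lemma~\ref{lem:flat}, the entries of $Q^s$, and hence those of $K^s$, are $O(1/n')$. Applying \eqref{eq:cut} to pairs of rows of $K^s$ gives
\[\|K^t\|_\infty=\|K^sKK^s\|_\infty=O(\eta)\le\gamma^t.\]
Theorem~\ref{thm:main} now provides an $O_m(1/D)$-spread perfect matching in each tuple of $\mc M$. Sample these independently and add them to the matching from Steps 3 and 4. To bound the probability that the result contains a set $S$, sum over the $2^{|S|}$ ways to divide $S$ between the two stages. This gives spread $O_m(1/D)$, and $m$ is bounded in terms of $k$ and $\eps$.
\end{proof}

\section{Counting $K_r$-factors in pseudorandom graphs}\label{sec:clique}

\begin{proof}[Proof of Theorem~\ref{thm:clique}]
Implicit constants depend on $r$. The least eigenvalue of $G$ is at most $-1$, so $n\ge1/\eps$. Let $W(x,y)=\one_{xy\in G}/p$, and let $P=W/n$ be the transition matrix of $G$.

We begin with a standard counting argument. For a graph $F$ with $1\in V(F)\subseteq[r]$ and functions $f_i$ bounded by $1$, put
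\[\tau_x(F;f)=\mb E\prod_{i\in V(F)\setminus\{1\}}f_i(x_i)\prod_{ij\in E(F)}W(x_i,x_j),\]
where $x_1=x$ and the other $x_i$ are independent and uniform.

Let $uv$ be an edge of $F$ with $u,v\ne1$, and fix all variables except $x_u,x_v$. Let $g_u(x_u)$ be the product of $W$ over the other edges at $u$, and define $g_v$ likewise. Then $0\le g_u,g_v\le p^{2-r}$. By the eigenvalue bound, replacing $W(x_u,x_v)$ by $1$ changes the average over $x_u,x_v$ by at most
\[\eps p^{r-2}\big(\mb Eg_u^2\cdot\mb Eg_v^2\big)^{1/2}\le\eps(\mb Eg_u+\mb Eg_v).\]
So deleting $uv$ changes $\tau_x(F;f)$ by at most $\eps(\tau_x(F-u;1)+\tau_x(F-v;1))$. Once all such edges are deleted, only edges at the vertex $1$ remain. Induction on $|V(F)|$ therefore gives $\tau_x(F;1)=1+O(\eps)$, and then
\begin{equation}\label{eq:count}
\tau_x(K_r;f)=\prod_{i=2}^r(Pf_i)(x)+O(\eps)\qquad\text{for every }x.
\end{equation}

Let $\mc K$ be the complete $r$-graph. Put $w_e=\kappa p^{-\binom r2}$ if $e$ is a clique of $G$, and $w_e=0$ otherwise. Taking all $f_i=1$ in \eqref{eq:count} gives \ref{Q1} with parameter $O(\eps)$. Taking all $f_i=z$, multiplying by $z_x$, summing over $x$, and using $\|P-J\|_2\le\eps$ gives \ref{Q2} with parameter $O(\eps)$.

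Finally, taking $f_2$ arbitrary and the other $f_i$ equal to $1$ gives
\[\|\A_{w-\kappa}-(r-1)(P-J)\|_\infty=O(\eps).\]
The rows of $P-J$ have Euclidean norm at most $d^{-1/2}$, so $\|(P-J)^2\|_\infty\le\sqrt{n/d}\cdot\eps p^{r-2}\le\eps$. Hence $\|\A_{w-\kappa}^2\|_\infty=O(\eps)$. Thus $w$ is $(O(\sqrt\eps),2)$-quasirandom, and Theorem~\ref{thm:main} applies.
\end{proof}

\section{Counting transversals}\label{sec:latin}

\begin{proof}[Proof of Theorem~\ref{thm:latin}]
Let $\mc K$ be complete $3$-partite and put $w=\one_L/N$, so that $\xi=\one_L/N-1/N^2$. Any two vertices in different parts lie in exactly one edge of $L$. Hence $\A_\xi=0$, and the sums in \ref{Q1} vanish. The hypothesis gives \ref{Q2} with parameter $O(\gamma_0)$. So Sections~\ref{sec:signed} and~\ref{sec:spread} apply with $t=1$, and we may assume $\delta\le1/100$. It remains to evaluate $Z_\theta$ more precisely.

Fix $\theta\in[0,2]$. Let $\rho(R)=Z_\theta(R)/Z_\theta$ and $b_j=\max_{|R|=j}|\rho(R)|$, with $b_j=0$ if there is no such $R$. By \eqref{eq:claim}, $b_j\le100^{-j}$.

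Consider \eqref{eq:KS} for a set $R$ of size $j\ge1$ and $x\in R$. The edges at $x$ that meet $R\setminus\{x\}$ have $\sum|\xi_e|=O(j/N)$. So we may replace $R\setminus e$ by $R\setminus\{x\}$ throughout, with an error $O(j/N)\max_{i\ge j-3}b_i$. Since $\A_\xi=0$, all terms with $T\not\supseteq e\setminus\{x\}$ then cancel. As $\theta\sum_{e\ni x}|\xi_e|\le4$, we obtain
\begin{equation}\label{eq:latin}
b_j\le4(b_{j+1}+b_{j+2})+r_j,\qquad\text{where }r_j=O(j/N)\max_{i\ge j-3}b_i.
\end{equation}
Downward induction gives $b_j\le\sum_{i\ge j}5^{i-j}r_i$. This first yields $b_j=O(50^{-j}/N)$ for $j\ge1$. Substituting that bound into $r_j$ yields $b_4,b_5=O(N^{-2})$.

Now repeat the derivation of \eqref{eq:latin} for $R=e\in\mc K$. The only term involving $\rho(\emptyset)$ is $\theta\xi_e$, and the rest sum to $O(b_4+b_5+N^{-1}\max_{i\ge1}b_i)$. Thus $\rho(e)=\theta\xi_e+O(N^{-2})$.

In \eqref{eq:derivative} the terms with $T\ne e$ cancel. Using $\sum_e\xi_e^2=1-1/N$ and $\sum_e|\xi_e|\le2N$, we find
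\[\frac d{d\theta}\log Z_\theta=-\sum_e\xi_e\rho(e)=-\theta+O(1/N).\]
So $Z_\theta=\exp(-\theta^2/2+O(1/N))$ uniformly on $[0,2]$. Since $\Theta\to1$ in probability, \eqref{eq:transfer} gives $\Phi(w)=(\e^{-1/2}+o(1))\Phi(\kappa)$. The number of transversals is $N^N\Phi(w)$, and $\Phi(\kappa)=N!^2/N^{2N}$.
\end{proof}

\end{document}
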